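\documentclass[12pt]{article}
\usepackage{fullpage,amsmath,amssymb,times}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newenvironment{proof}{\par\medskip\noindent{\bf Proof}~~}{\unskip\nobreak\hfill\hbox{$\Box$}\par\bigskip}
\newenvironment{remark}{\refstepcounter{theorem}\par\medskip\noindent{\bf Remark~\thetheorem~~}}{\unskip\nobreak\hfill\hbox{ $\oslash$}\par\bigskip}
\newenvironment{definition}{\refstepcounter{theorem}\par\medskip\noindent{\bf Definition~\thetheorem~~}}{\unskip\nobreak\hfill\hbox{ $\oslash$}\par\bigskip}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\gt}{{\mathfrak t}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Hom}{\operatorname{Hom}}

\title{A symplectic foliation of the seven-sphere}
\author{Claude}
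\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct a smooth foliation of codimension one of the standard
seven-sphere by symplectic leaves, that is, a Poisson structure of
constant rank six. Every exotic seven-sphere carries such a foliation
too, and so does some closed $3$-connected manifold in each odd
dimension at least seven. To our knowledge, the only spheres of
dimension greater than one known to have this property were the
three-sphere, by Reeb, and the five-sphere, by Mitsumatsu.

Our manifolds are open books. The page is assembled from symplectic
spaces with non-Hamiltonian torus actions, whose orbit spaces come from
a periodic Delzant polygon. The monodromy is a product of fibered Dehn
twists and of one twist along the orbits of a non-Hamiltonian circle
action.
\end{abstract}

\section{Introduction}
\label{intro}

Let $M$ be a closed connected smooth manifold of dimension $2n+1$. By a
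{\em symplectic foliation} of $M$ we mean a smooth foliation of
codimension one, together with a smooth two-form along the leaves which
is symplectic on each leaf. Equivalently, it is a Poisson structure on
$M$ of constant rank $2n$. The leafwise form is not required to extend
to a closed form on $M$. We prove that the sphere $S^7$ has a symplectic
foliation, for each of its smooth structures, and that for every
$n\geq 3$ there is a $3$-connected $M$ which has one. The precise
statements are Theorem \ref{connthm} and Theorem \ref{spherethm}.

Every odd-dimensional sphere has a smooth foliation of codimension one.
This is due to Reeb for $S^3$, to Lawson \cite{lawson} for $S^5$, $S^7$
and an infinite series of further spheres, and to Durfee \cite{durfee}
and Tamura \cite{tamura} in general. The Reeb foliation is symplectic,
because its leaves are oriented surfaces. Mitsumatsu \cite{mitsumatsu}
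discovered that Lawson's foliation of $S^5$ is symplectic as well. As
far as we know, the question whether any sphere of higher dimension has
a symplectic foliation has remained open, and no $2$-connected example
of dimension at least seven has been found.

The classical constructions start from an open book with binding $K$,
and produce a compact leaf $K\times S^1$. For $n\geq 3$ the link $K$ of
an isolated hypersurface singularity in $\C^{n+1}$ is simply connected,
and then $K\times S^1$ has no symplectic form. Mitsumatsu's use of a
Milnor fibration is therefore confined to dimension five. Our binding is
a torus of dimension $2n-1$, and the main difficulty is to remove all
the homology which such a binding brings with it.

The construction has parallels in the work of Duistermaat and Pelayo
\cite{dp}. They showed that a compact symplectic manifold with a torus
action with coisotropic principal orbits, Hamiltonian or not, can be
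rebuilt from two kinds of data. One is the orbit space, which is a
convex set with Delzant corners divided by a group of periods. The other
describes how the orbits are twisted as one moves around the periods,
and this twisting can be arbitrarily large without making the form
degenerate. We use analogues of both features, though not their classification
theorem. First, we let a period act on a Delzant polygon by a shear
instead of a translation. This gives symplectic pieces in which a chosen
circle in a torus bounds a disc, and in which Lagrangian discs can be
read off from the polygon. Second, we twist along the orbits of a
non-Hamiltonian circle action. The twist does not preserve the symplectic
form, but it preserves its deformation class, and a foliation needs no
more than that. This twist is what allows us to kill the homology classes
with nonzero symplectic area, see Remark \ref{fluxrem}.

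The proof begins with a compact symplectic manifold $W$ of dimension
$2n$, made of a flat torus bundle over a punctured disc and of copies of
the pieces just mentioned. Its boundary is a torus. We then find a
collection of twists of $W$ whose vanishing classes are bases of
$H_2(W)$, $H_3(W)$ and of the groups in the complementary degrees. This
is Proposition \ref{basisprop}, and it is the heart of the paper. The
open book whose monodromy is the product of these twists is
$3$-connected and has a symplectic foliation. For $n=3$ it is a homotopy
sphere, and further Dehn twists take it through all $28$ oriented smooth
structures. For $n\geq 4$ we do not obtain a sphere, and the existence
problem for $S^{2n+1}$, $n\geq 4$, is left open. See Remark
\ref{higherrem}.

Section \ref{modelsec} contains the local model and Section
\ref{pagesec} the page. The twists are constructed and analyzed in
Section \ref{twistsec}, and the foliation in Section \ref{folsec}. The
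two theorems are proved in Section \ref{spheresec}. The appendix, Section
\ref{varsec}, collects what we need about the homology of open books.

Several other works are related to ours. Mori \cite{mori} extended
Mitsumatsu's construction on $S^5$. Kasuya, Kodama, Mitsumatsu and Mori
\cite{kkmm} exhibited the Milnor fibers involved as Lefschetz fibrations
by two-dimensional tori, so our page is a higher-dimensional relative of
theirs. The passage from open books with suitable binding to symplectic
foliations was studied by Osorno Torres \cite{osorno}, and Proposition
\ref{folprop} is a case of that method. Gironella and Toussaint \cite{gt}
found symplectic foliations on many simply connected five-manifolds.
General existence theorems hold for open manifolds, by Fernandes and
Frejlich \cite{ff}, and for conformally symplectic leaves, by Bertelson
and Meigniez \cite{bm}. Among our tools, the local model is a symplectic
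version of the Tate curve, compare Mumford \cite{mumford}. The spheres in
Section \ref{twistsec} are matching cycles in the sense of Donaldson and
Seidel \cite{seidel}. The three-dimensional ones are familiar from fiber
products of elliptic surfaces, compare Smith, Thomas and Yau \cite{sty}.
For fibered Dehn twists in general see Perutz \cite{perutz}.

\section{A local model}
\label{modelsec}

The purpose of this section is to fill in a flat torus bundle over a
punctured disc whose holonomy is a transvection. Homology has integer
coefficients throughout the paper.

Let $\gt$ be a real vector space of dimension $2g$, with a lattice
$\Gamma$ and a symplectic form $\sigma$ which is integral and unimodular
on $\Gamma$. We write $T=\gt/\Gamma$, regard $\sigma$ also as a
symplectic form on $T$, and identify $H_k(T)$ with $\Lambda^k\Gamma$. The
Hamiltonian vector field $v$ of a function $f$ is defined by
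$-{\rm i}_v\sigma=df$. For a primitive element $u\in\Gamma$ put
\[
\mu_u(y)=\sigma(y,u),\qquad \tau_u(y)=y+\mu_u(y)\,u .
\]
The circle action on $T$ generated by $u$ is not Hamiltonian, but
$\mu_u$ modulo $\Z$ is a circle-valued momentum mapping for it. The
transvection $\tau_u$ preserves $\Gamma$ and $\sigma$, and so acts
symplectically on $T$.

Fix $u$. On $\gt\times\R\times\R$, with points $(x,\eta,s)$, consider the
symplectic form $\Omega=\sigma+d\eta\wedge ds$ and the function
$\xi=\mu_u(x)$. We also use the coordinates $(y,\rho,s)$, where
\begin{equation}
y=x+s\,\xi\,u,\qquad \rho=\eta-\xi^2/2 .
\label{yrho}
\end{equation}
The pull-back of $\sigma$ by $y$ is $\sigma+\xi\,d\xi\wedge ds$. Hence
$\Omega$ equals $\sigma+d\rho\wedge ds$ in the new coordinates too, and
the translations $y\mapsto y+h$, $h\in\Gamma$, preserve $\Omega$. In the
old coordinates they read
\begin{equation}
(x,\eta,s)\mapsto (x+h-s\,e\,u,\ \eta+e\,\xi+e^2/2,\ s),
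\qquad e=\mu_u(h)\in\Z .
\label{periods}
\end{equation}
They therefore define a symplectic action of $\Gamma/\Z u$ on
$X=(\gt/\Z u)\times\R\times(\R/\Z)$.

The map $(\xi,\eta)$ is a momentum mapping for a free action of
$\R^2/\Z^2$ on $X$. For $k\in\Z$ put
\[
f_k=\eta-k\,\xi+k^2/2=\rho+(\xi-k)^2/2 .
\]
The inequalities $f_k\geq0$, $k\in\Z$, define an infinite convex polygon
$\Delta$ in the $(\xi,\eta)$-plane. Its edges lie on the lines $f_k=0$,
and its vertices are the points where $f_k=f_{k+1}=0$. The normals
$(-k,1)$ and $(-k-1,1)$ are a basis of $\Z^2$, so every vertex is a
Delzant corner. On $\Delta$ we have $\rho\geq-1/8$, and the region
$\rho>0$ lies in the interior.

Let $\widetilde Y$ be the symplectic cut of $X$ along $\Delta$, see
\cite{lerman,lmtw}. It is obtained from the part of $X$ over $\Delta$ by
collapsing, at each point, the orbit of the subtorus generated by those
$f_k$ which vanish there. Over the open set $X_k\subset X$ on which
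$f_l>0$ for all $l\neq k,k+1$, the symplectic manifold $\widetilde Y$ is
the reduction of $X_k\times\C^2$ at $f_k=\pi|z_0|^2$,
$f_{k+1}=\pi|z_1|^2$.

The function $f_k$ composed with (\ref{periods}) is $f_{k-e}$. Thus
$\Gamma/\Z u$ permutes the $f_k$ and their flows, and acts
symplectically on $\widetilde Y$. The action is free and proper, because
it covers the action of a lattice by translations on $\gt/\R u$.

\begin{definition}
$Y_u$ is the quotient by $\Gamma/\Z u$ of the open subset $\rho<1$ of
$\widetilde Y$.
\end{definition}

\begin{lemma}
The subsets $\rho\leq c$ of $Y_u$, for $c<1$, are compact. The subset
$0<\rho<1$ is the quotient of $T\times(0,1)\times\R$, with the form
$\sigma+d\rho\wedge ds$, by the identification
\[
(y,\rho,s)\sim(\tau_u(y),\rho,s+1).
\]
\label{collarlem}
\end{lemma}
\begin{proof}
The first statement follows from $\rho\geq-1/8$ and the compactness of
$T$. Nothing is collapsed where $\rho>0$. By (\ref{yrho}), increasing $s$
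by one while keeping $x$ and $\eta$ fixed replaces $y$ by $\tau_u(y)$ and
does not change $\rho$.
\end{proof}

Now choose a $\sigma$-orthogonal decomposition
$\Gamma=\Gamma_1\oplus\Gamma'$ in which $\Gamma_1$ has rank two and
contains $u$, and write $T=T_1\times T'$ accordingly. The formulas above
involve the second summand only through translations. Hence
\begin{equation}
Y_u=Z\times T'
\label{split}
\end{equation}
as symplectic manifolds, compatibly with Lemma \ref{collarlem}, where the
four-manifold $Z$ is the model for $\Gamma_1$ and $u$. It will matter
that $Y_u$ itself was defined without a decomposition, so that we may
use different ones for the same $Y_u$. Let $c_u\subset T_1$ be the circle
on which $\mu_u\in 1/2+\Z$. Its homology class is $\pm u$.

\begin{lemma}
For $s_0\in\R$, the set $\xi=1/2$, $s=s_0$ defines an embedded Lagrangian
open disc $L_{s_0}$ in $Z$, whose part in the region $\rho>0$ is
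$c_u\times(0,1)\times\{s_0\}$. If $s_0-s_1\notin\Z$, then $L_{s_0}$ and
$L_{s_1}$ meet only at their common center, and they do so transversally.
\label{disclem}
\end{lemma}
\begin{proof}
Take $u'\in\Gamma_1$ with $\sigma(u',u)=1$ and write
$x=\xi u'+\vartheta u$. Then
\[
\Omega=d\xi\wedge d\vartheta+d\eta\wedge ds
=df_0\wedge d(s+\vartheta)+df_1\wedge d(-\vartheta).
\]
So $z_0=\sqrt{f_0/\pi}\;e^{2\pi i(s+\vartheta)}$ and
$z_1=\sqrt{f_1/\pi}\;e^{-2\pi i\vartheta}$ are Darboux coordinates on a
neighborhood of the part over $\xi=1/2$. On that part $f_0=f_1$, and
$L_{s_0}$ is a disc in the Lagrangian plane
$z_1=e^{2\pi i s_0}\,\overline{z_0}$. These planes are transverse to each
other. The nontrivial periods move the line $\xi=1/2$ off itself, so the
disc embeds in $Z$. Finally $\mu_u(y)=\xi$, which gives the description
in the region $\rho>0$.
\end{proof}

Let $u^\perp$ be the $\sigma$-orthogonal of $u$ in $\Gamma$, and define
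\begin{equation}
R^k_u=u\wedge\Lambda^{k-1}(u^\perp)=u\wedge\Lambda^{k-1}\Gamma'
=(\tau_u-1)\,\Lambda^k\Gamma .
\label{Rdef}
\end{equation}
The last equality holds because
$\Lambda\Gamma=\Lambda\Gamma_1\otimes\Lambda\Gamma'$, and $\tau_u-1$ sends
$u'$ to $u$ and annihilates $1$, $u$ and $u\wedge u'$.

\begin{lemma}
View $T$ as the subset $\rho=1/2$, $s=s_0$ of $Y_u$. Then the boundary
map $H_{k+1}(Y_u,T)\to H_k(T)$ is injective with image $R^k_u$, and
$\pi_1(Y_u)=\Gamma/\Z u$.
\label{localhomlem}
\end{lemma}
\begin{proof}
Let $L$ be the closed disc $\rho\leq1/2$ in $L_{s_0}$. Lowering $\eta$
linearly, with $x$ and $s$ fixed, commutes with the torus action and with
(\ref{periods}). It defines a deformation retraction of $Z$ onto the part
$Z_0$ over $\partial\Delta$. A point over the interior of an edge has
exactly one representative with $s=s_0$, because the circle collapsed
there has direction $(-k,1)$. Over the vertex there is a single point.
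Hence the retraction identifies $Z_0$ with $(T_1\cup L)/L$, and the
inclusion of $T_1\cup L$ in $Z$ is a homotopy equivalence.

By (\ref{split}), the pair $(Y_u,T)$ is therefore homotopy equivalent to
$((T_1\cup L)\times T',T)$. The group $H_{k+1}$ of this pair is
$[L]\times H_{k-1}(T')$, and $\partial L$ has class $\pm u$. Both
statements follow.
\end{proof}

\section{The page}
\label{pagesec}

From now on $g\geq2$ and $n=g+1$. We glue copies of the local model into
a flat bundle, obtaining a symplectic manifold $W$ of dimension $2n$, and
we describe its homology by linear algebra.

\subsection{Construction}

Let $\Gamma$ have the basis $u_0,\ldots,u_{2g-1}$, and define $\sigma$ by
\[
\sigma(u_{i+1},u_i)=1\quad(0\leq i\leq 2g-2),\qquad
\sigma(u_i,u_l)=0\quad(|i-l|\geq2).
\]
The Pfaffian of this form is $\pm1$. Put $m=2g(4g+2)$, and extend the
basis to a sequence $u_0,\ldots,u_{m-1}$ by $u_{j+2g}=u_j$. We write
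$\tau_j$, $R^k_j$, $Y_j$ for $\tau_u$, $R^k_u$, $Y_u$ with $u=u_j$. The
following is the homological form of the well-known chain relation.

\begin{lemma}
$\tau_{m-1}\cdots\tau_1\tau_0=1$.
\label{chainlem}
\end{lemma}
\begin{proof}
Let $C=\tau_{2g-1}\cdots\tau_0$. Within the basis we have
$\tau_i(u_{i+1})=u_{i+1}+u_i$ and $\tau_i(u_{i-1})=u_{i-1}-u_i$, while
$\tau_i$ fixes the other basis elements. It follows that $Cu_i=u_{i-1}$
for $1\leq i\leq2g-1$, and $Cu_0=u_0-u_1+\cdots-u_{2g-1}$. Therefore
$C^{2g}-C^{2g-1}+\cdots-C+1=0$. Multiplying by $C+1$ gives
$C^{2g+1}=-1$, so $C^{4g+2}=1$.
\end{proof}

Choose real numbers $p_0<p_1<\cdots<p_{m-1}$ such that the discs
$D_j=\{p\in\C\mid\pi|p-p_j|^2<1\}$ have disjoint closures. Let $D$ be a
large closed disc centered on the real axis, and $A$ an annular collar of
$\partial D$, such that the closures of the $D_j$ lie in the interior of
$D\setminus A$. Let $D^-$ be the part of $D$ strictly below the real
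axis.

Slit $D\setminus\{p_0,\ldots,p_{m-1}\}$ along the vertical segments which
run upward from the $p_j$ to $\partial D$, and take the product with $T$.
Glue the point $(y,p)$ on the left edge of the $j$-th slit to
$(\tau_j(y),p)$ on the right edge. The result is a flat $T$-bundle
$W^\circ$ over the punctured disc. The sum of $\sigma$ and the standard
area form is a symplectic form on it.

On $D_j\setminus\{p_j\}$ use the coordinates $\rho=\pi|p-p_j|^2$ and $s$,
where $2\pi s$ is the counterclockwise angle from the slit. The area form
is $d\rho\wedge ds$. By Lemma \ref{collarlem}, the part of $W^\circ$ over
$D_j\setminus\{p_j\}$ is the subset $0<\rho<1$ of $Y_j$, as a symplectic
manifold.

\begin{definition}
The {\em page} $(W,\omega)$ is the union of $W^\circ$ and the $Y_j$, glued
along these open subsets.
\end{definition}

The projection of $W^\circ$ extends to a continuous map $W\to D$ which
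sends the subset $\rho\leq0$ of $Y_j$ to $p_j$. Using this map and Lemma
\ref{collarlem} one sees that $W$ is Hausdorff and compact. The part of
$W$ over $D^-$ is the product $W^-=T\times D^-$. By Lemma \ref{chainlem},
the flat bundle is trivial over $A$. We identify the part of $W$ over $A$
with $T\times A$ by the flat trivialization which agrees with that of
$W^-$. In particular $\partial W=T\times\partial D$, and its homology is
the exterior algebra of $\Gamma\oplus\Z\delta$, where $\delta$ is the
class of $\partial D$.

\subsection{Homology}

Let $K^k$ be the kernel of the sum map
$\bigoplus_{j=0}^{m-1}R^k_j\to\Lambda^k\Gamma$, and $I^k$ its image.

\begin{lemma}
$W$ is simply connected, and there are exact sequences
\begin{equation}
0\to\Lambda^{k+1}\Gamma/I^{k+1}\to H_{k+1}(W)\to K^k\to0,
\label{exact}
\end{equation}
in which the first map is induced by the inclusion of a fiber $T$ of
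$W^-$. For $q\in\Lambda^k\Gamma$, the image in $K^k$ of the class
$q\wedge\delta$ has component $\pm(\tau_0-1)q$ in $R^k_0$.
\label{homlem}
\end{lemma}
\begin{proof}
The inclusion of $D^-\cup\bigcup_jD_j$ in $D$ is a homotopy equivalence
after the points $p_j$ have been removed from both. Hence the inclusion
of $W^-\cup\bigcup_jY_j$ in $W$ is a homotopy equivalence. The $Y_j$ are
disjoint, and both $W^-$ and $Y_j\cap W^-$ deformation retract onto a
fiber. By Lemma \ref{localhomlem} and van Kampen's theorem,
$\pi_1(W)$ is the quotient of $\Gamma$ by the $u_j$, which is trivial. By
excision,
\[
H_{k+1}(W,W^-)=\bigoplus_jH_{k+1}(Y_j,T)=\bigoplus_jR^k_j ,
\]
and the boundary map to $H_k(W^-)=\Lambda^k\Gamma$ is the sum map. This
gives (\ref{exact}).

In the punctured disc, $\partial D$ is homotopic to a loop which stays in
$D^-$ except for one passage above each $p_j$, inside $D_j$, in the order
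$j=0,1,\ldots,m-1$. Transport a cycle of class $q$ along this loop. The
part over the first passage is a chain in $Y_0$ with boundary
$\pm(\tau_0q-q)$, and the rest lies in $W^-$ and the other $Y_j$.
\end{proof}

The form $\sigma$ identifies $\Lambda^k\Gamma$ with $H^k(T)$. Together
with Poincar\'e duality this gives an isomorphism
\[
*:\Lambda^k\Gamma\to\Lambda^{2g-k}\Gamma
\]
which commutes with all the $\tau_j$. For $w,v\in\Gamma$ we have
$w\wedge*v=\pm\sigma(w,v)\,[T]$, with a fixed sign. By (\ref{Rdef}), $*$
maps $R^k_j$, $I^k$, $K^k$ isomorphically onto $R^{2g-k}_j$, $I^{2g-k}$,
$K^{2g-k}$.

For $0\leq i\leq2g-1$, the group $R^2_i$ has the basis
\begin{equation}
u_i\wedge u_l\quad(0\leq l\leq2g-1,\ |l-i|\geq2),\qquad
u_i\wedge(u_{i-1}+u_{i+1})\quad(\mbox{if }0<i<2g-1).
\label{R2}
\end{equation}

\begin{lemma}
$I^k=\Lambda^k\Gamma$ for $k=1,3,2g-1$, and $I^{2g}=0$. The group $I^2$ is
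the kernel of the surjection $\sigma:\Lambda^2\Gamma\to\Z$. The elements
in {\em(\ref{R2})}, with repetitions up to sign omitted, are a basis of
$I^2$.
\label{Ilem}
\end{lemma}
\begin{proof}
The case $k=1$ is clear, and $*$ gives the case $k=2g-1$. The $\tau_j$
act trivially on $\Lambda^{2g}\Gamma$. The elements in (\ref{R2}) are the
$u_i\wedge u_l$ with $|l-i|\geq2$ and the differences
$u_i\wedge u_{i+1}-u_{i-1}\wedge u_i$. They form a basis of the kernel of
$\sigma$.

For $k=3$, consider $u_a\wedge u_b\wedge u_c$ with
$0\leq a<b<c\leq2g-1$. It lies in $R^3_a$ if $b>a+1$, and in $R^3_c$ if
$c>b+1$. There remains the case $a=b-1$, $c=b+1$. Since $g\geq2$, we have
$b+2\leq2g-1$ or $b-2\geq0$. Accordingly,
\[
u_{b+1}\wedge(u_b+u_{b+2})\wedge u_{b-1}\in R^3_{b+1}
\quad\mbox{or}\quad
u_{b-1}\wedge(u_{b-2}+u_b)\wedge u_{b+1}\in R^3_{b-1}.
\]
In each case one term is the given monomial up to sign, and the other is
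already known to lie in $I^3$.
\end{proof}

\section{Twists}
\label{twistsec}

We now construct diffeomorphisms of $W$ and determine their variations in
degrees two and three. The variation $\Var_\phi$, and what it means for
$\phi$ to be carried by a pair of groups, are defined in Section
\ref{varsec}.

\subsection{Spheres}

\begin{definition}
A pair $\alpha=(i,l)$ with $0\leq i<l\leq m-1$ is {\em of the first kind}
if $i\geq1$ and $l=i+2g$. It is {\em of the second kind} if $l\leq2g$,
$u_i\neq u_l$ and $\sigma(u_i,u_l)=0$. Below, $\alpha$ always ranges over
the pairs of these two kinds.
\end{definition}

The pair $(0,2g)$ has been left out on purpose. Its place will be taken
by the twist in Subsection \ref{circless}. For $g=2$ there are $35$ pairs
of the first kind, and those of the second kind are $(0,2)$, $(0,3)$,
$(1,3)$, $(2,4)$, $(3,4)$.

For each $\alpha=(i,l)$ choose an embedded arc from $p_i$ to $p_l$ whose
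interior lies in $D^-\setminus A$, which is radial in $D_i$ and $D_l$,
and which avoids the other $D_j$. Write $W_\alpha$ for the open subset
$Y_i\cup W^-\cup Y_l$ of $W$.

Let $\alpha$ be of the first kind, and $u=u_i=u_l$. Choose an orthogonal
decomposition $\Gamma=\Gamma_1\oplus\Gamma_\alpha$ with $\Gamma_1$ of rank
two containing $u$, and write $T=T_1\times T_\alpha$. By (\ref{split}),
$W_\alpha=V_\alpha\times T_\alpha$ for a symplectic four-manifold
$V_\alpha$. The product of $c_u$ with the interior of the arc is a
Lagrangian cylinder in $V_\alpha$. By Lemma \ref{disclem} it is closed
off smoothly by a disc at each end. This gives a Lagrangian two-sphere
$S_\alpha\subset V_\alpha$.

Let $\alpha$ be of the second kind, and $u=u_i$, $w=u_l$. These are
orthogonal members of a basis of $\Gamma$, so they extend to a symplectic
basis. Hence there is an orthogonal decomposition
$\Gamma=\Gamma_1\oplus\Gamma_2\oplus\Gamma_\alpha$, with $\Gamma_1$ and
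$\Gamma_2$ of rank two, $u\in\Gamma_1$ and $w\in\Gamma_2$. Write
$T=T_1\times T_2\times T_\alpha$. Now $W_\alpha=V_\alpha\times T_\alpha$
for a symplectic six-manifold $V_\alpha$. The product of $c_u\times c_w$
with the interior of the arc is Lagrangian in $V_\alpha$. At $p_i$ it is
closed off by the product of a disc of Lemma \ref{disclem} with $c_w$,
and at $p_l$ by the product of $c_u$ with such a disc. These are solid
tori with meridians $c_u$ and $c_w$. So we obtain a Lagrangian
three-sphere $S_\alpha\subset V_\alpha$.

In both cases let $d=\dim S_\alpha$, so that $\dim T_\alpha=2n-2d$. The
Dehn twist in $S_\alpha$, see \cite[Sec.~16c]{seidel}, is a
symplectomorphism of $V_\alpha$ supported in an arbitrarily small
Weinstein neighborhood of $S_\alpha$. Its product with the identity of
$T_\alpha$ extends by the identity to a symplectomorphism $t_\alpha$ of
$W$, which is the identity over $A$. Let
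\[
G^k_\alpha\subset H_k(W)\quad\mbox{be the image of}\quad
[S_\alpha]\times H_{k-d}(T_\alpha).
\]

\begin{lemma}
Put $R^k_\alpha=(\tau_i-1)\Lambda^k\Gamma$ if $\alpha=(i,l)$ is of the
first kind, and $R^k_\alpha=(\tau_i-1)(\tau_l-1)\Lambda^k\Gamma$ if it is
of the second kind. Let $K^k_\alpha\subset K^k$ consist of the elements
with components $q$ at $i$ and $-q$ at $l$, where $q\in R^k_\alpha$, and
all other components zero. Then $[S_\alpha]\times H_{k+1-d}(T_\alpha)$ is
mapped isomorphically onto $K^k_\alpha$, and $*K^k_\alpha=K^{2g-k}_\alpha$.
In every degree $k$, the twist $t_\alpha$ is carried by
$(G^k_\alpha,G^{2n-k}_\alpha)$.
\label{spherelem}
\end{lemma}
\begin{proof}
Let $\gamma\in\Lambda\Gamma_\alpha=H_*(T_\alpha)$. The cycle
$S_\alpha\times\gamma$ lies in $W_\alpha$. Its parts in $Y_i$ and $Y_l$
have opposite boundaries, equal to $\pm u\wedge\gamma$ for the first kind
and to $\pm u\wedge w\wedge\gamma$ for the second. As in (\ref{Rdef}),
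these classes make up $R^k_\alpha$, and they determine $\gamma$. The
statement about $*$ holds because $*$ commutes with $\tau_i$ and
$\tau_l$.

Let $U$ be a closed disc bundle neighborhood of $S_\alpha$ in $V_\alpha$
which contains the support of the Dehn twist in its interior, and let $B$
be one of its fibers. The group $H_*(U,\partial U)$ has the basis $[B]$,
$[U]$. By the Picard--Lefschetz formula the variation of the Dehn twist
sends $[B]$ to $\pm[S_\alpha]$. It sends $[U]$ to $H_{2d}(U)=0$. A class
$x\in H_k(W,\partial W)$ restricts to a class
$[B]\times\gamma+[U]\times\gamma'$ of $(U,\partial U)\times T_\alpha$, and
then
\[
\Var_{t_\alpha}x=\pm[S_\alpha]\times\gamma,\qquad
x\cdot([S_\alpha]\times\gamma'')=\pm\,\gamma\cdot\gamma''
\]
for all $\gamma''\in H_{2n-k-d}(T_\alpha)$. The signs depend only on the
degrees. The intersection pairing of $T_\alpha$ is unimodular, so the
last statement follows.
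\end{proof}

\subsection{Bases}

Let $a_0\in H_2(W)$ be the image of an element of $\Lambda^2\Gamma$ on
which $\sigma$ takes the value one. By Lemma \ref{Ilem}, every
$q\in\Lambda^2\Gamma$ has image $\sigma(q)\,a_0$. Put $v=u_1$, and define
\[
a_1=v\wedge\delta\in H_2(W),\qquad
a_0^*=[T]\in H_{2g}(W),\qquad a_1^*=(*v)\wedge\delta\in H_{2g}(W).
\]
Note that $2g=2n-2$ and $2g-1=2n-3$.

\begin{proposition}
The following homology groups of $W$ are free, and
\begin{align*}
H_2(W)&=\Z a_0\oplus\Z a_1\oplus\textstyle\bigoplus_\alpha G^2_\alpha, &
H_{2n-2}(W)&=\Z a_0^*\oplus\Z a_1^*\oplus
\textstyle\bigoplus_\alpha G^{2n-2}_\alpha,\\
H_3(W)&=\textstyle\bigoplus_\alpha G^3_\alpha, &
H_{2n-3}(W)&=\textstyle\bigoplus_\alpha G^{2n-3}_\alpha .
\end{align*}
The classes $a_0$, $a_1$, $a_0^*$, $a_1^*$ are nonzero.
\label{basisprop}
\end{proposition}
\begin{proof}
The group $K^1$ consists of the integral relations among
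$u_0,\ldots,u_{m-1}$. Pairs of the second kind have $K^1_\alpha=0$. Those
of the first kind give the relations $u_i=u_{i+2g}$ with $i\geq1$.
Because $u_1,\ldots,u_{2g}$ is a basis of $\Gamma$, these form a basis of
the subgroup of $K^1$ on which the component at the index $0$ vanishes.
By Lemma \ref{homlem}, that component of the image of $a_1$ is
\[
\pm(\tau_0-1)u_1=\pm u_0,
\]
a generator of $R^1_0$. Hence $K^1$ is the direct sum of the $K^1_\alpha$
and of the infinite cyclic group generated by the image of $a_1$. The
class $a_0$ generates $\Lambda^2\Gamma/I^2\cong\Z$, so the first formula
follows from (\ref{exact}) and Lemma \ref{spherelem}.

Apply $*$ to this argument. The $K^{2g-1}_\alpha$ give a direct sum
decomposition of the subgroup of $K^{2g-1}$ on which the component at $0$
vanishes. That component of the image of $a_1^*$ is $\pm*u_0$, a
generator of $R^{2g-1}_0$. Since $I^{2g}=0$, the second formula follows.

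By Lemma \ref{Ilem} and (\ref{exact}), $H_3(W)=K^2$ and
$H_{2g-1}(W)=K^{2g-2}=*K^2$. So it remains to show that
$K^2=\bigoplus_\alpha K^2_\alpha$. The $K^2_\alpha$ of the first kind
allow us to move each component with index greater than $2g$ down to the
index in $\{1,\ldots,2g\}$ congruent to it modulo $2g$. More precisely,
\[
\bigoplus_{j=0}^{m-1}R^2_j=\bigoplus_{j=0}^{2g}R^2_j\ \oplus
\bigoplus_{\alpha\ \mbox{\scriptsize of the first kind}}K^2_\alpha .
\]
We must therefore find the kernel of the sum map on
$\bigoplus_{j=0}^{2g}R^2_j$. Use the bases (\ref{R2}), recalling that
$R^2_{2g}=R^2_0$. By Lemma \ref{Ilem}, each basis element is mapped to a
basis element of $I^2$, up to sign. The element
$u_i\wedge(u_{i-1}+u_{i+1})$ occurs only at the index $i$. The element
$u_i\wedge u_l$, with $i+2\leq l\leq2g-1$, occurs at the indices $i$ and
$l$, and also at the index $2g$ if $i=0$. So the kernel has a basis with
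one relation for each such pair $(i,l)$, and one for each pair $(l,2g)$
with $2\leq l\leq2g-1$. These are exactly the pairs of the second kind,
and each relation generates the corresponding $K^2_\alpha$.
\end{proof}

\subsection{A twist along a circle action}
\label{circless}

Let $\chi:A\to[0,1]$ be a smooth function of the radius, equal to $0$
near the inner boundary of $A$ and to $1$ near $\partial D$. Define
\[
\beta(y,p)=(y+\chi(p)\,v,\ p)\qquad\mbox{on }T\times A .
\]
Since $v\in\Gamma$, this map is the identity near both boundary
components of $T\times A$. We extend it by the identity to $W$.

\begin{lemma}
The two-forms $\omega_t=\omega+t\,d\chi\wedge{\rm i}_v\sigma$, $t\in\R$,
are symplectic on $W$, and $\beta^*\omega=\omega_1$. In degree two,
$\beta$ is carried by $(\Z a_0\oplus\Z a_1,\ \Z a_0^*\oplus\Z a_1^*)$. In
degree three its variation is zero.
\label{betalem}
\end{lemma}
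\begin{proof}
The added term is compactly supported in the interior of $T\times A$. On
$T\times A$, the form $\omega_t$ is the pull-back of $\omega$ by the
diffeomorphism $(y,p)\mapsto(y+t\chi(p)v,p)$. This proves the first
statement.

Represent $x\in H_k(W,\partial W)$ by a chain which is the product of a
cycle in $\partial W$ with a radial interval over $A$. Then $\beta$
changes this chain by the trace of that cycle under the circle action
generated by $v$. Thus $\Var_\beta x$ is the image in $H_k(W)$ of
$\pm v\wedge\partial x$. Also, the intersection number of $x$ with a
class coming from $\partial W$ equals, up to sign, the intersection
number of $\partial x$ with that class in $\partial W$.

For $k=2$, write $\partial x=w+e\,\delta$ with $w\in\Gamma$ and $e\in\Z$.
Then
\[
\Var_\beta x=\pm(\sigma(v,w)\,a_0+e\,a_1),\qquad
x\cdot a_1^*=\pm\sigma(v,w),\qquad x\cdot a_0^*=\pm e ,
\]
with signs independent of $x$. This is the assertion in degree two.

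For $k=3$, write $\partial x=q+w\wedge\delta$ with $q\in\Lambda^2\Gamma$
and $w\in\Gamma$. By Lemma \ref{Ilem}, $\Lambda^{2g-1}\Gamma$ maps to zero
in $H_{2g-1}(W)$. So $\partial x$ has zero intersection with all of
$\Lambda^{2g-1}\Gamma$, which forces $w=0$. Then $v\wedge\partial x$ lies
in $\Lambda^3\Gamma$, and this group maps to zero in $H_3(W)$, again by
Lemma \ref{Ilem}.
\end{proof}

\section{The foliation}
\label{folsec}

Let $\phi$ be a diffeomorphism of $W$ which is the identity near
$\partial W$, and let $M(W,\phi)$ be the open book defined in Section
\ref{varsec}. We call $\phi$ {\em admissible} if there is a smooth path
of symplectic forms $\omega_t$, $0\leq t\leq1$, from $\omega_0=\omega$ to
$\omega_1=\phi^*\omega$, all equal to $\omega$ on a fixed neighborhood of
$\partial W$. By Lemma \ref{betalem}, $\psi\circ\beta$ is admissible for
every symplectomorphism $\psi$ which is the identity near $\partial W$.

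\begin{proposition}
If $\phi$ is admissible, then $M(W,\phi)$ has a symplectic foliation. It
has exactly one compact leaf, which is a torus of dimension $2n$. Every
other leaf is diffeomorphic to $T\times\R^2$ or to the interior of $W$.
\label{folprop}
\end{proposition}
\begin{proof}
Reparametrize the path $\omega_t$ to be constant near its ends. Foliate
the mapping torus $W_\phi$ by the pages $W\times\{\theta\}$, and give the
page with parameter $\theta\in[0,1]$ the form $\omega_\theta$. Since
$\phi^*\omega_0=\omega_1$, this is a smooth leafwise symplectic form on
$W_\phi$.

Choose a half-open collar $A'\subset A$ of $\partial D$ over which $\phi$
is the identity and $\omega_t=\omega$. The union of
$\partial W\times B^2$ with the part of $W_\phi$ over $A'$ is an open
subset $T\times N$ of $M(W,\phi)$, where $N$ is an open solid torus. We
use coordinates $(\zeta,r,\theta)$ on $N$, in which $\zeta$ is the angle
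on $\partial D$ and $(r,\theta)$, $r<3$, are polar coordinates. We arrange
that $B^2$ is the disc $r\leq2$, and that the sets on which $\theta$ is
constant and $2\leq r<3$ are the copies of $A'$ in the pages.

Take smooth nonnegative functions $\lambda_1,\lambda_2,\lambda_3$ of $r$
as follows. The function $\lambda_1$ is constant near $0$ and is positive
exactly for $r<1$. The function $\lambda_2$ is supported in $(1/2,3/2)$,
and $\lambda_2(1)>0$. The function $\lambda_3$ is positive exactly for
$r>1$. Then
\[
\lambda=\lambda_1\,d\zeta+\lambda_2\,dr+\lambda_3\,d\theta
\]
is a smooth one-form without zeros on $N$. For $r\leq1$ it involves only
$\zeta$ and $r$, and for $r\geq1$ only $r$ and $\theta$. Hence
$\lambda\wedge d\lambda=0$. The leaves of the resulting foliation of $N$
are planes in the region $r<1$, the torus $r=1$, and cylinders in the
region $r>1$ which prolong the copies of $A'$.

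This foliation is coorientable and $N$ is orientable. So we can orient
its leaves compatibly with the area forms of the copies of $A'$. By a
partition of unity, there is a smooth positive leafwise area form $\nu$
on $N$ which agrees with these area forms for $r\geq2$. Foliate
$T\times N$ by the products of $T$ with the leaves of $N$. The form
$\sigma+\nu$ is symplectic on each of them, because a two-form on a
surface is closed. For $r\geq2$, both the foliation and the form agree
with those on $W_\phi$. The description of the leaves follows from that
in $N$.
\end{proof}

\begin{remark}
Suppose that $\phi$ preserves $\omega$. Then $[\omega]$ vanishes on the
image of $\Var_\phi$ in degree two, whereas it takes the value one on
$a_0$. By Lemma \ref{booklem}, $H_2(M(W,\phi))$ is then nonzero. So a
$2$-connected open book requires a monodromy which changes the class of
$\omega$ relative to the boundary. The twist $\beta$ does this because
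${\rm i}_v\sigma$ is not exact, that is, because the circle action
generated by $v$ is not Hamiltonian.
\label{fluxrem}
\end{remark}

\section{The seven-sphere}
\label{spheresec}

\subsection{Highly connected examples}

Let $\psi$ be the product of all the $t_\alpha$, each taken once, in any
order, and put
\begin{equation}
\phi=\psi\circ\beta .
\label{phidef}
\end{equation}

\begin{theorem}
For every $n\geq3$, the manifold $M(W,\phi)$ is closed, $3$-connected and
of dimension $2n+1$. It has a symplectic foliation whose only compact
leaf is a torus.
\label{connthm}
\end{theorem}
\begin{proof}
The diffeomorphism $\phi$ is admissible, so Proposition \ref{folprop}
gives the foliation.

By Lemma \ref{spherelem}, Lemma \ref{betalem} and Proposition
\ref{basisprop}, the factors of $\phi$ satisfy the hypotheses of Lemma
\ref{productlem} in degrees two and three. In degree three, $\beta$ is
carried by the pair of zero groups. Moreover $H_{2n-3}(W)$ is free.
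Therefore $\Var_\phi$ is bijective in degree two and surjective in degree
three.

The page is simply connected and its boundary is connected, so
$H_1(W,\partial W)=0$. Lemma \ref{booklem} now shows that $M(W,\phi)$ is
simply connected and has no homology in degrees two and three. The
Hurewicz theorem completes the proof.
\end{proof}

\begin{remark}
For $n\geq4$ our argument stops at degree four. If $g\geq3$, then $u_0$,
$u_2$, $u_4$ are mutually orthogonal basis elements. The class
$u_0\wedge u_2\wedge u_4$ lies in $R^3_\alpha$ for each of the pairs
$(0,2)$, $(2,4)$, $(0,4)$, and so the sum of these three groups
$K^3_\alpha$ is not direct. We do not know whether another choice of page
or monodromy yields $S^{2n+1}$ for $n\geq4$.
\label{higherrem}
\end{remark}

\subsection{The smooth structure}

Now let $g=2$ and $n=3$. By Theorem \ref{connthm} and Poincar\'e duality,
$M(W,\phi)$ is a homotopy seven-sphere. We do not determine its smooth
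structure. Instead we show that the monodromy can be changed so as to
produce any of them. The group $\Theta_7$ of oriented homotopy
seven-spheres is cyclic of order $28$, by Kervaire and Milnor \cite{km}.

\begin{lemma}
$W$ contains two Lagrangian three-spheres which meet transversally in
exactly one point.
\label{A2lem}
\end{lemma}
\begin{proof}
Take the pairs $(0,2)$ and $(0,3)$. For both of them we can use the
decomposition $\Gamma=\Gamma_1\oplus\Gamma_2$, in which $\Gamma_2$ is the
unimodular sublattice spanned by $u_2$ and $u_3$, and $\Gamma_1$ is its
orthogonal complement. Note that $u_0\in\Gamma_1$. Choose the two arcs to
leave $p_0$ at different angles $s_0$ and $s_1$, and to be disjoint
otherwise. Then the spheres can meet only in $Y_0=Z\times T_2$, where they
are $L_{s_0}\times c_{u_2}$ and $L_{s_1}\times c_{u_3}$. The discs meet
transversally in one point by Lemma \ref{disclem}. So do the circles,
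because $\sigma(u_3,u_2)=1$.
\end{proof}

The union of these spheres has a compact neighborhood $P$ in the interior
of $W$ which is the plumbing of two copies of the disc cotangent bundle
of $S^3$. Thus $P$ is diffeomorphic to $S^3\times S^3$ with an open disc
removed. Let $h$ be the product of the Dehn twists in the two spheres,
both supported in the interior of $P$. It is a symplectomorphism of $W$.
We use the following published results.

\begin{itemize}
\item[a)] $P$ is the Milnor fiber of $z_0^3+z_1^2+z_2^2+z_3^2$, and $h$ is
its monodromy, up to isotopy relative to the boundary. The characteristic
polynomial of $h$ on $H_3(P)$ is $X^2-X+1$. For $k\geq1$, the open book
$M(P,h^k)$ is the link $\Sigma(k,3,2,2,2)$ of
$z^k+z_0^3+z_1^2+z_2^2+z_3^2$. For $k=1$ this is the standard $S^7$. See
\cite{milnor,agv,kauffman}.
\item[b)] $\Sigma(5,3,2,2,2)$ is a generator of $\Theta_7$. See Brieskorn
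\cite{brieskorn}.
\item[c)] Let ${\cal I}$ be the group of isotopy classes, relative to the
boundary, of the diffeomorphisms of $P$ which fix $\partial P$ and act
trivially on $H_3(P)$. There is an exact sequence
\[
0\to\Theta_7\to{\cal I}\to H^3(P;\Z)\to0 .
\]
The first map extends a diffeomorphism of a six-disc, fixed near its
boundary, by the identity. The second is equivariant for conjugation by
any diffeomorphism of $P$ which fixes $\partial P$. See Kreck
\cite{kreck}, and Krannich \cite[Sec.~1]{krannich} for this formulation.
\end{itemize}

We also use the standard fact that if the monodromy of a
seven-dimensional open book is composed with a diffeomorphism supported
in a six-disc, then the open book changes by connected sum with the
corresponding element of $\Theta_7$. Indeed, the change consists of
cutting along a six-disc in a page and regluing by that diffeomorphism.

\begin{lemma}
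Relative to $\partial P$, the map $h^6$ is isotopic to a diffeomorphism
supported in a disc. The corresponding element $\Sigma$ generates
$\Theta_7$.
\label{h6lem}
\end{lemma}
\begin{proof}
By a), the class of $h^6$ lies in ${\cal I}$. It commutes with $h$, so its
image in $H^3(P;\Z)$ is fixed by $h$. Since $1$ is not a root of
$X^2-X+1$, that image is zero. The first statement now follows from c).

The open book $M(P,h^{-1})$ is $M(P,h)=S^7$ with the opposite orientation.
Hence
\[
\Sigma(5,3,2,2,2)=M(P,h^6h^{-1})=S^7\,\#\,\Sigma
\]
up to orientation, and b) gives the second statement.
\end{proof}

\begin{theorem}
Every smooth homotopy seven-sphere, and in particular the standard sphere
$S^7$, has a symplectic foliation whose only compact leaf is a
six-dimensional torus. Consequently it has a smooth Poisson structure of
constant rank six.
\label{spherethm}
\end{theorem}
\begin{proof}
Let $\phi$ be as in (\ref{phidef}), and let $k\geq0$. The diffeomorphism
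$h^{6k}\circ\phi=(h^{6k}\circ\psi)\circ\beta$ is admissible. By
Proposition \ref{folprop}, $M(W,h^{6k}\circ\phi)$ has a symplectic
foliation of the required kind.

The diffeomorphism type of an open book depends only on the smooth
isotopy class of its monodromy relative to the boundary. By Lemma
\ref{h6lem}, $M(W,h^{6k}\circ\phi)$ is therefore the connected sum of the
homotopy sphere $M(W,\phi)$ with $k$ copies of a generator of $\Theta_7$.
As $k$ runs from $0$ to $27$, every element of $\Theta_7$ occurs.
\end{proof}

\section{The homology of open books}
\label{varsec}

The material in this appendix is classical in nature. Lemma \ref{booklem}
is standard, see for instance Kauffman \cite{kauffman}. Lemma
\ref{productlem} adapts the argument by which the variation of an
isolated singularity is shown to be triangular in a distinguished basis,
see \cite{agv}.

Let $W$ be any compact connected oriented manifold of dimension $2n$ with
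nonempty boundary, and let $\phi$ be a diffeomorphism of $W$ which is the
identity near $\partial W$. The mapping torus $W_\phi$ is the quotient of
$W\times[0,1]$ by $(x,1)\sim(\phi(x),0)$. Its boundary is
$\partial W\times S^1$. The {\em open book} with page $W$ and monodromy
$\phi$ is the closed manifold
\[
M(W,\phi)=W_\phi\cup(\partial W\times B^2),
\]
where $B^2$ is a closed two-disc. If $c$ is a relative cycle of
$(W,\partial W)$, then $\phi(c)-c$ is an absolute cycle. This defines the
{\em variation} $\Var_\phi:H_k(W,\partial W)\to H_k(W)$.

\begin{lemma}
Write $M=M(W,\phi)$. If $W$ is simply connected, then so is $M$. There is
an exact sequence
\[
\cdots\to H_k(W,\partial W)\xrightarrow{\ \Var_\phi\ }H_k(W)\to H_k(M)
\to H_{k-1}(W,\partial W)\xrightarrow{\ \Var_\phi\ }H_{k-1}(W)\to\cdots .
\]
\label{booklem}
\end{lemma}
\begin{proof}
If $W$ is simply connected, then $\pi_1(W_\phi)$ is generated by a circle
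$\{x\}\times S^1$ with $x\in\partial W$, and this circle bounds a disc in
$M$. The first statement follows from van Kampen's theorem.

The space $M$ is homeomorphic to the quotient of $W_\phi$ in which each
circle $\{x\}\times S^1$, $x\in\partial W$, is collapsed to a point. The
map from $(W\times[0,1],\partial(W\times[0,1]))$ to $(M,W)$ is then a
relative homeomorphism. So $H_{k+1}(M,W)=H_k(W,\partial W)$, and the
boundary map of the pair $(M,W)$ becomes $\pm\Var_\phi$.
\end{proof}

\begin{definition}
Let $G\subset H_k(W)$ and $G'\subset H_{2n-k}(W)$ be subgroups. Let
$b:H_k(W,\partial W)\to\Hom(G',\Z)$ be given by the intersection pairing.
We say that in degree $k$ the diffeomorphism $\phi$ is {\em carried by}
$(G,G')$ if $\Var_\phi=J\circ b$ for an isomorphism $J$ from
$\Hom(G',\Z)$ onto $G$.
\end{definition}

\begin{lemma}
Suppose that in degree $k$ the diffeomorphisms $\phi_1,\ldots,\phi_N$ are
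carried by pairs $(G_i,G_i')$ such that
\[
H_k(W)=\bigoplus_iG_i,\qquad H_{2n-k}(W)=\bigoplus_iG_i' .
\]
Then the variation of $\phi=\phi_N\circ\cdots\circ\phi_1$ is surjective in
degree $k$. It is bijective if $H_{2n-k-1}(W)$ is torsion-free.
\label{productlem}
\end{lemma}
\begin{proof}
Write $\Var_{\phi_i}=J_i\circ b_i$. By Lefschetz duality and the universal
coefficient theorem, the map
\[
b=(b_1,\ldots,b_N):H_k(W,\partial W)\to\Hom(H_{2n-k}(W),\Z)
=\bigoplus_i\Hom(G'_i,\Z)
\]
is surjective. It is bijective if $H_{2n-k-1}(W)$ is torsion-free.

Let $\iota:H_k(W)\to H_k(W,\partial W)$ be the natural map. For
$x\in H_k(W,\partial W)$, put $x_i=(\phi_{i-1}\circ\cdots\circ\phi_1)_*x$
and $\gamma_i=\Var_{\phi_i}x_i\in G_i$. Telescoping sums give
\[
\Var_\phi x=\sum_i\gamma_i,\qquad x_i=x+\sum_{l<i}\iota\gamma_l .
\]
Since $b_ix_i=J_i^{-1}\gamma_i$, it follows that
\[
b_ix=J_i^{-1}\gamma_i-\sum_{l<i}b_i\,\iota\,\gamma_l .
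\]
In other words $b=Q\circ\Var_\phi$, where
$Q:\bigoplus_iG_i\to\bigoplus_i\Hom(G'_i,\Z)$ is block triangular with the
isomorphisms $J_i^{-1}$ on the diagonal. So $Q$ is an isomorphism, and
$\Var_\phi=Q^{-1}\circ b$.
\end{proof}

\end{document}
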